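\documentclass[11pt]{amsart}
\numberwithin{equation}{section}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

\begin{document}

\title[Analytic solvability and solution operators]{An algebraic criterion for analytic solvability\\ and for solution operators in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a polynomial in $n\ge2$ variables. We determine when $P(D)$ is surjective on the real analytic functions on $\R^n$, and when it has a continuous linear right inverse on $C^\infty(\R^n)$. Both properties are decided by the polynomials that arise as limits of $c_jP(x_j+r_jz)$ with real centers $x_j$: each irreducible factor of each limit must be, up to a constant, a real polynomial that changes sign. The first property involves the principal part of $P$ at small scales, and the second involves $P$ at large scales. This evaluates in every dimension the Phragm\'en--Lindel\"of conditions of H\"ormander and of Meise, Taylor and Vogt, for which geometric characterizations were available for $n\le4$ and $n\le3$, respectively. As a consequence, both properties are algorithmically decidable, and both hold for every real harmonic symbol.
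\end{abstract}

\maketitle

\section{Introduction}

A \emph{Phragm\'en--Lindel\"of condition} on a complex variety $V\subset\C^n$ requires that plurisubharmonic functions which are controlled at the real points of $V$ be bounded by a multiple of $|\Im z|$. Conditions of this kind govern two classical questions about an operator $P(D)$ with constant coefficients, where $D=-i\partial$.

The first is whether $P(D)u=g$ has a real analytic solution on $\R^n$ for every real analytic $g$. De Giorgi and Cattabriga \cite{DegCat71} proved that it does when $n=2$, and Piccinini \cite{Pic73} gave counterexamples for $n=3$. H\"ormander \cite{Hor73} then showed that solvability is equivalent to a Phragm\'en--Lindel\"of condition on the zero variety of the principal part. The second question, due to L.~Schwartz, is whether solutions in $C^\infty(\R^n)$ can be chosen to depend linearly and continuously on $g$. Meise, Taylor and Vogt \cite{MeiTayVog90} showed that this is equivalent to another such condition, on the zero variety of $P$ itself.

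These conditions quantify over all plurisubharmonic functions on a singular variety, so they leave open the problem of recognizing the polynomials that satisfy them. H\"ormander solved this problem for analytic solvability when $n=3$, where the answer is local hyperbolicity. The case $n=4$ was settled three decades later by Braun, Meise and Taylor \cite{BraMeiTay04}. They derived necessary conditions from limit varieties along real curves, and proved them sufficient for analytic curves and for surfaces in $\C^3$. For right inverses, the answer when $n=2$ is hyperbolicity \cite{MeiTayVog90}. Algebraic surfaces, and hence operators in three variables, are treated in \cite{BraMeiTay05,BraMeiTay06}. To our knowledge, both recognition problems have remained open in higher dimensions. We solve them for every $n$.

Let $n\ge2$, and let $V(f)$ be the complex zero set of a holomorphic function $f$. A function on $V=V(f)$ is called \emph{plurisubharmonic} (psh) if it is locally bounded above, psh on the regular part of $V$, and equal at each singular point to its upper limit along the regular part. The two conditions are the following.

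\smallskip
\noindent$\PL_\loc(\xi)$, for $\xi\in V\cap\R^n$: there are $A>0$ and $r_1\ge r_2>0$ such that every psh function $u$ on $V\cap B_{r_1}(\xi)$ with $u\le1$, and with $u\le0$ at the real points, satisfies
\begin{equation}\label{eq:PLloc}
u(z)\le A|\Im z|\qquad\text{on }V\cap B_{r_2}(\xi).
\end{equation}

\noindent$\PL(\log)$, for algebraic $V$: there is $A>0$ such that for each $\rho\ge1$ there is $B>0$ with the following property. Every psh function $u$ on $V$ with $u\le|\Im z|+O(\log(2+|z|))$ and $u\le\rho|\Im z|$ satisfies
\begin{equation}\label{eq:PLlog}
u(z)\le A|\Im z|+B\log(2+|z|)\qquad\text{on }V.
\end{equation}

Let $P$ be a complex polynomial of degree $m\ge1$, with principal part $P_m$. The results recalled above read as follows.
\begin{itemize}
\item[(H)] $P(D)$ is surjective on the space $\mathcal A(\R^n)$ of real analytic functions if and only if $V(P_m)$ satisfies $\PL_\loc(\xi)$ at every $\xi\in V(P_m)\cap\R^n$ with $|\xi|=1$. See \cite{Hor73}, and \cite{BraMeiTay04} for this formulation.
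\item[(MTV)] $P(D)$ has a continuous linear right inverse on $C^\infty(\R^n)$ if and only if it has one on $\mathcal D'(\R^n)$, and if and only if $V(P)$ satisfies $\PL(\log)$. See \cite{MeiTayVog90,MeiTayVog98}.
\end{itemize}

A \emph{blow-up} of $f$ is a nonzero locally uniform limit on $\C^n$ of the form
\begin{equation}\label{eq:blowup}
Q(z)=\lim_{j\to\infty}c_jf(x_j+r_jz),\qquad x_j\in\R^n,\quad r_j>0,\quad c_j>0.
\end{equation}
We write $\cB_\xi(f)$ for the set of blow-ups with $x_j\to\xi$ and $r_j\to0$. For a polynomial $P$, we write $\cB_\infty(P)$ for the set of blow-ups with $r_j\to\infty$ and arbitrary centers. All these limits are polynomials. We say that $Q$ has \emph{dense real zeros} if every polynomial that vanishes on $V(Q)\cap\R^n$ vanishes on $V(Q)$. Equivalently, each irreducible factor of $Q$ is a constant multiple of a real polynomial that takes both signs on $\R^n$; see Lemma \ref{lem:dense}. Nonzero constants have this property.

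We begin with the local condition on an arbitrary analytic hypersurface.

\begin{Theorem}\label{thm:local}
Let $f\not\equiv0$ be holomorphic near $\xi\in\R^n$, with $f(\xi)=0$. Then $V(f)$ satisfies $\PL_\loc(\xi)$ if and only if every $Q\in\cB_\xi(f)$ has dense real zeros.
\end{Theorem}

The centers must be allowed to move. For $f=z_2^2-z_1^3$ and $\xi=0$, the fixed center $0$ gives only $z_2^2$, which has dense real zeros. The centers $(-j^{-2},0)$ and the scales $j^{-3}$ give $z_2^2+1$, which does not.

Together with (H), Theorem \ref{thm:local} answers the first question.

\begin{Theorem}\label{thm:analytic}
The operator $P(D)$ is surjective on $\mathcal A(\R^n)$ if and only if, for every $\xi\in V(P_m)\cap\R^n$ with $|\xi|=1$, every $Q\in\cB_\xi(P_m)$ has dense real zeros.
\end{Theorem}

The same criterion, at large scales, answers the second one. The polynomial $P$ need not be real or homogeneous.

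\begin{Theorem}\label{thm:inverse}
The operator $P(D)$ has a continuous linear right inverse on $C^\infty(\R^n)$, or equivalently on $\mathcal D'(\R^n)$, if and only if every $Q\in\cB_\infty(P)$ has dense real zeros.
\end{Theorem}

The necessity of these criteria is close to the necessary conditions of \cite{BraMeiTay04,BraMeiTay06}, and is proved by similar means. The main new assertion is their sufficiency. Since only polynomials of bounded degree appear in them, they can be checked by a finite procedure.

\begin{Corollary}\label{cor:decidable}
Fix $n$ and $m$. The polynomials of degree $m$ for which $P(D)$ is surjective on $\mathcal A(\R^n)$ form a semialgebraic set. So do those for which $P(D)$ has a continuous linear right inverse on $C^\infty(\R^n)$. Polynomial inequalities describing these two sets can be computed from $n$ and $m$.
\end{Corollary}

The criteria also apply to varieties whose singularities are not classified.

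\begin{Corollary}\label{cor:harmonic}
The following statements hold:
\begin{itemize}
\item[i)] if $P_m$ is real and harmonic, then $P(D)$ is surjective on $\mathcal A(\R^n)$;
\item[ii)] if $P$ is real and harmonic, then $P(D)$ has a continuous linear right inverse on $C^\infty(\R^n)$;
\item[iii)] let $f\not\equiv0$ be a real analytic, real-valued solution near $\xi$ of a linear second order elliptic equation $Lf=0$ with real analytic, real-valued coefficients. If $f(\xi)=0$, then $V(f)$ satisfies $\PL_\loc(\xi)$.
\end{itemize}
\end{Corollary}

For instance, i) and ii) cover every real polynomial of degree at most one in each variable, such as the determinant and the permanent of a matrix of independent variables.

\subsection{Strategy of the argument}
The method comes from Vita's work \cite{Vit26} on ratios of elliptic solutions under zero set inclusion. There, an estimate that is uniform over all centers and scales is proved by contradiction. One selects a scale at which it fails almost maximally, blows up, and obtains a polynomial limit to which the information on the real zero set is transferred. The stratification of the zero set is never examined. The contradiction comes from the following algebraic fact, also used in \cite{LogMal15}.

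\begin{Lemma}[Murdoch \cite{Mur64}; in this form, \cite{Vit26}]\label{lem:murdoch}
A nonzero real harmonic polynomial divides every real polynomial that vanishes on its real zero set.
\end{Lemma}

In particular, real harmonic polynomials have dense real zeros. We drop the elliptic equation, keep this property of the limits as the only hypothesis, and apply the scheme to psh functions on $V$. The quantity to be bounded, uniformly in the real center $x$, is
$$
\phi(r)=\frac1r\sup_{V\cap B_r(x)}u.
$$
The exponent $1$ is critical: $|\Im z|$ is a legitimate limit, so a Liouville theorem based on growth alone is not available. We proceed in three steps:
\begin{itemize}
\item[$1)$] at each center, the scales split into a bounded number of ranges, and in the interior of each range $V$ is close to one cone. If $\phi$ becomes unbounded, it does so within a single range;
\item[$2)$] a second blow-up shows that, near a generic real ray of this cone, the sheets of $V$ are real over real points. On the corresponding complex lines, the one-dimensional Phragm\'en--Lindel\"of estimate crosses the whole range without loss;
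\item[$3)$] the normalized limit of $u$ therefore vanishes on a nonpluripolar family of lines in each component of the cone. This forces it to vanish identically.
\end{itemize}

The count in $1)$ is an elementary analogue of the bound on the number of nonconical scales in \cite{CheNabVal15}. The reality property in $2)$ corresponds to hyperbolicity in conoids at regular points, which in \cite{BraMeiTay04} is derived from $\PL_\loc$; here we derive it from the algebraic hypothesis. The passage from real rays to the whole variety goes back to Sibony and Wong \cite{SibWon80}. Braun, Meise and Taylor used it to prove radial estimates about a fixed center \cite{BraMeiTay99,BraMeiTay03}. The blow-up argument supplies the uniformity in the center, and this turns a radial estimate into \eqref{eq:PLloc} or \eqref{eq:PLlog}.

\subsection{Structure of the paper}
Section \ref{sec:blowups} studies the blow-ups and proves the reality of the sheets. Section \ref{sec:decay} contains the uniform bound on $\phi$. In Section \ref{sec:proofs} we construct the test functions needed for necessity and prove the results stated above. Appendix \ref{app:psh} records the facts about psh functions that we use.\\

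{\bf Notation.} We write $z=(z',z_n)\in\C^{n-1}\times\C$. The open ball in $\C^n$ with center $x$ and radius $r$ is $B_r(x)$, and $B_r=B_r(0)$. If $G$ is a ball or a disc, then $G_\theta$ is the concentric one with $\theta$ times its radius. The upper semicontinuous regularization of $w$ is $w^*$. Constants $C$ are independent of the index $j$. We use Hurwitz's theorem in the following form: if $f_j\to Q\not\equiv0$ locally uniformly, then the zeros of $Q$ are exactly the limits of zeros of $f_j$.

\section{Blow-ups and their real zeros}\label{sec:blowups}
We treat two cases together, and write $V=V(f)$ in both.

In the \emph{local case}, $f$ and $\xi$ are as in Theorem \ref{thm:local}, and $N$ is the order of vanishing of $f$ at $\xi$. A sequence $(x_j,r_j)$ of real centers and scales is \emph{admissible} if $x_j\to\xi$ and $r_j\to0$. We set $\cB=\cB_\xi(f)$.

In the \emph{global case}, $f=P$ is a polynomial of degree $N$. A sequence is \emph{admissible} if $r_j\to\infty$. We set $\cB=\cB_\infty(P)$.

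\subsection{Conical ranges of scales}
For real $x$, expand $f(x+z)=\sum_kf_{x,k}(z)$ into homogeneous polynomials of degree $k$, and put
$$
a_k(x)=\max_{|z|\le1}|f_{x,k}(z)|,\qquad T_x(r)=\max_{0\le k\le N}a_k(x)r^k.
$$
In the local case, fix $R\in(0,1]$ such that $f$ is holomorphic and bounded on $B_{4R}(\xi)$, and $a_N$ is bounded away from zero at the real points of $B_R(\xi)$. We only consider such centers. Since $T_x(r)\ge a_N(x)r^N$, Cauchy's estimates give, for $\gamma\ge1$ and $\lambda\in\C^*=\C\setminus\{0\}$,
\begin{equation}\label{eq:tail}
\Big|\sum_{k>N}f_{x,k}(\lambda z)\Big|\le C_\gamma|\lambda|\,T_x(|\lambda|)\qquad\text{if }|z|\le\gamma,\quad\gamma|\lambda|\le2R.
\end{equation}
In the global case this sum is zero.

\begin{Lemma}\label{lem:scales}
The following properties hold:
\begin{itemize}
\item[i)] every admissible sequence has a subsequence along which the functions $f(x_j+r_jz)/T_{x_j}(r_j)$ converge to a blow-up. Every element of $\cB$ is a polynomial of degree at most $N$;
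\item[ii)] for each $x$, at most $N$ points divide $(0,\infty)$ into intervals on each of which $T_x(r)=a_d(x)r^d$ for a single $d$;
\item[iii)] suppose that $T_x(r)=a_d(x)r^d$ on $[s,S]$, with $S\le R$ in the local case. If $\gamma\ge1$, $|z|\le\gamma$ and $s\le|\lambda|\le S/\gamma$, then
\begin{equation}\label{eq:cone}
\left|\frac{f(x+\lambda z)}{a_d(x)\lambda^d}-\frac{f_{x,d}(z)}{a_d(x)}\right|\le C_\gamma\left(\frac s{|\lambda|}+\frac{|\lambda|}S\right),
\end{equation}
where $C_\gamma$ is independent of $x$, $s$ and $S$.
\end{itemize}
\end{Lemma}

\begin{proof}
The polynomials $\sum_{k\le N}r^kf_{x,k}/T_x(r)$ stay in a compact set that does not contain zero. With \eqref{eq:tail}, this gives the convergence in i). Any other normalization $c_j$ with a nonzero limit changes the limit only by a constant factor. Point ii) holds because $\log T_x$ is a maximum of at most $N+1$ affine functions of $\log r$.

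For iii), use $a_ks^k\le a_ds^d$ when $k<d$, and $a_kS^k\le a_dS^d$ when $d<k\le N$. The remaining terms are bounded by \eqref{eq:tail}, since $|\lambda|\le|\lambda|/S$ in the local case.
\end{proof}

\subsection{Polynomials with dense real zeros}

\begin{Lemma}\label{lem:dense}
Let $Q_1,\dots,Q_l$ be the distinct irreducible factors over $\C$ of a nonconstant polynomial $Q$. Then $Q$ has dense real zeros if and only if each $Q_i$ is a constant multiple of a real polynomial that changes sign on $\R^n$. In that case, for every polynomial $\Delta$ not divisible by $Q_i$, there is a real zero of $Q_i$ at which $\Delta\ne0$.
\end{Lemma}

\begin{proof}
Suppose that $Q$ has dense real zeros and that $Q_i$ does not divide $\Delta$. Then $\Delta\prod_{k\ne i}Q_k$ does not vanish identically on $V(Q_i)$, so it is nonzero at some real zero of $Q$. That point is a zero of $Q_i$, which proves the last assertion.

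The polynomial $\overline Q_i$, obtained by conjugating the coefficients, vanishes at all real zeros of $Q_i$. Hence $Q_i$ divides $\overline Q_i$, and we may take $Q_i$ real. Choosing for $\Delta$ a nonzero partial derivative of $Q_i$, we find a real zero with nonzero gradient. So $Q_i$ changes sign.

Conversely, an irreducible real polynomial that changes sign divides every real polynomial vanishing on its real zeros \cite[Theorem 4.5.1]{BocCosRoy98}. Apply this to the real and imaginary parts of a polynomial that vanishes on $V(Q)\cap\R^n$.
\end{proof}

\subsection{Reality of the sheets}
Let $p\in V(Q)$. A \emph{box} for $Q$ at $p$ is a product $G\times D$ of a ball $G\subset\C^{n-1}$ centered at $p'$ and a disc $D$ centered at $p_n$, with the following property: $V(Q)\cap(\overline G\times\overline D)$ is the graph of a function $g$ that is holomorphic near $\overline G$ and takes values in $D_{1/2}$. If $p$ is real and $Q$ has dense real zeros, then $V(Q)$ is invariant under conjugation by Lemma \ref{lem:dense}. Hence $g$ is real at real points.

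The graph may carry a multiplicity, so that several sheets of $V$ converge to it. The next lemma shows that all of them are real in the local case, and real up to a bounded error in the global case.

\begin{Lemma}\label{lem:sheets}
Assume that every element of $\cB$ has dense real zeros. Let $Q$ be a blow-up along an admissible sequence $(x_j,r_j)$, and let $G\times D$ be a box for $Q$ at a real point. Set
$$
\delta_j=\max\big\{|\Im t|:\ y\in\overline{G_{1/4}}\cap\R^{n-1},\ t\in D,\ f(x_j+r_j(y,t))=0\big\}.
$$
In the local case, $\delta_j=0$ for all large $j$. In the global case, $r_j\delta_j$ is bounded.
\end{Lemma}

\begin{proof}
Let $f_j=c_jf(x_j+r_j\,\cdot)\to Q$. For large $j$, the function $f_j$ has no zeros on $\overline G\times\partial D$, and it has zeros in $\{z'\}\times D$ for each $z'\in\overline G$. Define
$$
h_j(z')=\max\{|\Im(t-g(z'))|:\ t\in D,\ f_j(z',t)=0\}.
$$
This function is continuous on $\overline G$, and psh in $G$ by Lemma \ref{lem:fiber}. Moreover $\varepsilon_j=\max_{\overline G}h_j\to0$. Suppose that the conclusion fails. Along a subsequence we then have $\delta_j>0$, and also $r_j\delta_j\to\infty$ in the global case.\\

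{\bf Step 1: choice of a new center.}
Let $\varrho$ be the radius of $G$, and choose a real point $b_j\in\overline{G_{1/4}}$ with $h_j(b_j)=\delta_j$. Consider the pluriharmonic function
$$
q_j(z')=16\varrho^{-2}\varepsilon_j\Re\sum_{k<n}(z_k-b_{j,k})^2.
$$
It satisfies $|q_j|+|\nabla q_j|\le C\varepsilon_j$ on $G$. Let $y_j$ maximize $h_j-q_j$ over $\overline G\cap\R^{n-1}$, and put $\tau_j=h_j(y_j)$. Comparison with $b_j$ gives $0\le q_j(y_j)\le\tau_j-\delta_j\le\varepsilon_j$. Therefore
$$
y_j\in\overline{G_{1/2}},\qquad\delta_j\le\tau_j\le\varepsilon_j.
$$
The psh function $h_j-q_j-\tau_j+q_j(y_j)$ is at most $C\varepsilon_j$ on $G$, and it is nonpositive at the real points. By Lemma \ref{lem:harmonic} ii), it is at most $C\varepsilon_j|\Im z'|$ on $G_{3/4}$. Since $y_j$ is real, we obtain
\begin{equation}\label{eq:flat}
h_j(z')\le\tau_j+C\varepsilon_j|z'-y_j|\qquad\text{on }G_{3/4}.
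\end{equation}

{\bf Step 2: the second blow-up.}
As $g(y_j)$ is real, there is $t_j\in D$ with $f_j(y_j,t_j)=0$ and $|\Im t_j|=\tau_j$. The sequence
$$
\big(x_j+r_j(y_j,\Re t_j),\ r_j\tau_j\big)
$$
is admissible. Passing to a subsequence, it gives a blow-up $\tilde Q\in\cB$, which is a limit of multiples of $f_j((y_j,\Re t_j)+\tau_j\zeta)$. We may also assume that $\nabla g(y_j)\to\nu\in\R^{n-1}$. By construction, $\tilde Q$ vanishes at one of the two points $(0,\pm i)$.

Every zero $\zeta$ of $\tilde Q$ is a limit of zeros of these rescaled functions. For large $j$, the corresponding zeros of $f_j$ lie in $G_{3/4}\times D$. Dividing \eqref{eq:flat} by $\tau_j$ and expanding $g$ at $y_j$, we get
$$
|\Im(\zeta_n-\nu\cdot\zeta')|\le1\qquad\text{for all }\zeta\in V(\tilde Q).
$$
Thus, whenever $|\Im\sigma|>1$, the polynomial $\zeta'\mapsto\tilde Q(\zeta',\nu\cdot\zeta'+\sigma)$ has no complex zeros and is constant. It follows that $\tilde Q$ is a polynomial in $\zeta_n-\nu\cdot\zeta'$ alone. It therefore has one of the factors $\zeta_n-\nu\cdot\zeta'\mp i$. Such a factor has no real zeros, and this contradicts Lemma \ref{lem:dense}.
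\end{proof}

\section{Linear bounds at all real centers}\label{sec:decay}
The following statement contains the sufficiency part of all three theorems.

\begin{Proposition}\label{prop:decay}
Assume that every element of $\cB$ has dense real zeros. Let $x_j\in\R^n$ and $0<\rho_j\le R_j$, and let $u_j\ge0$ be psh on $V\cap B_{2R_j}(x_j)$. Suppose that:
\begin{itemize}
\item in the local case, $x_j\to\xi$, $R_j=R$, and $u_j=0$ at the real points;
\item in the global case, $\rho_j\to\infty$ and $u_j\le\rho_j|\Im z|$.
\end{itemize}
With the convention $\sup\emptyset=0$, set
$$
M_j(r)=\sup_{V\cap B_r(x_j)}u_j,\qquad\phi_j(r)=M_j(r)/r.
$$
If the sequence $\phi_j(R_j)$ is bounded, then so is the sequence $\phi_j(\rho_j)$.
\end{Proposition}

\begin{proof}
Suppose that $\phi_j(\rho_j)\to\infty$ along a subsequence. We pass to further subsequences without changing notation. Since $M_j$ is nondecreasing,
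\begin{equation}\label{eq:trivial}
\phi_j(r)\le(r'/r)\,\phi_j(r')\qquad\text{for }r\le r'\le R_j.
\end{equation}

{\bf Step 1: selection of a conical range and of a scale.}
Lemma \ref{lem:scales} ii) divides $[\rho_j,R_j]$ into at most $N+1$ intervals. We may assume that their number is constant, and that along each sequence of endpoints $\phi_j$ either is bounded or tends to infinity. One of the intervals, say $[s_j,S_j]$, then satisfies
\begin{equation}\label{eq:range}
\phi_j(s_j)\to\infty,\qquad\phi_j(S_j)\le C.
\end{equation}
We may also assume that $T_{x_j}(r)=a_d(x_j)r^d$ on this interval with $d$ independent of $j$, and that
$$
f_{x_j,d}/a_d(x_j)\to Q,
$$
where $Q\ne0$ is homogeneous of degree $d$.

Put $L_j=\phi_j(s_j)^{1/2}\to\infty$. By \eqref{eq:trivial} and \eqref{eq:range} we have $L_j^2\le CS_j/s_j$. So for large $j$ we have $L_js_j\le S_j$, and $\phi_j(L_js_j)\ge L_j$ by \eqref{eq:trivial}. Choose $r_j\in[L_js_j,S_j]$ at which $\phi_j$ is at least half of its supremum over this interval. Using \eqref{eq:trivial} once more, we obtain
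\begin{equation}\label{eq:scale}
\phi_j(r_j)\to\infty,\qquad r_j/s_j\to\infty,\qquad S_j/r_j\to\infty,
\end{equation}
together with $\phi_j(r)\le2\phi_j(r_j)$ for $r_j\le r\le S_j$.\\

{\bf Step 2: rescaling and the limiting cone.}
The sequence $(x_j,r_j)$ is admissible. By \eqref{eq:cone} and \eqref{eq:scale},
$$
f_j(z):=\frac{f(x_j+r_jz)}{a_d(x_j)r_j^d}\longrightarrow Q(z)
$$
locally uniformly. Thus $Q\in\cB$. On $V_j=V(f_j)$, define $v_j(z)=u_j(x_j+r_jz)/M_j(r_j)$. The choice of $r_j$ gives
\begin{equation}\label{eq:normal}
\sup_{V_j\cap B_1}v_j=1,\qquad\sup_{V_j\cap B_t}v_j\le2t\quad\text{for }1\le t\le S_j/r_j.
\end{equation}
In particular $V_j\cap B_1\ne\emptyset$, so $d\ge1$.

After a real rotation we may assume that $Q(0,\dots,0,1)\ne0$. Let $Q_1,\dots,Q_l$ be the distinct irreducible factors of $Q$. They are homogeneous, and we normalize them to be monic in $z_n$. Let $\Delta(z')$ be $z_1$ times the discriminant of $Q_1\cdots Q_l$ with respect to $z_n$. This is a nonzero homogeneous polynomial, and no $Q_i$ divides it. The set
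$$
W=\{z\in V(Q):\ \Delta(z')\ne0\}
$$
is a complex manifold, invariant under multiplication by $\C^*$, and a finite unbranched cover of $\{\Delta\ne0\}$. Its connected components are the sets $W_i=W\cap V(Q_i)$. At every point of $W$ there are arbitrarily small boxes, and we only use boxes $G\times D$ with $\Delta\ne0$ on $\overline G$.

In such a box, with graph function $g$, define
$$
v(z',g(z'))=\Big(\limsup_{j\to\infty}\ \max\{v_j(z',t):\ t\in D,\ f_j(z',t)=0\}\Big)^*.
$$
Near a point of $W$ common to two boxes, the two maxima agree for large $j$, because the zeros of $f_j$ converge to $V(Q)$. By Lemma \ref{lem:fiber} and \eqref{eq:normal}, this defines a psh function $v\ge0$ on $W$, with $v\le1$ on $W\cap B_1$.\\

{\bf Step 3: real rays throughout the range.}
Fix $i$. By Lemma \ref{lem:dense} there is a real point $p\in W_i$. Choose a box $G\times D$ at $p$, with graph function $g$, and take $\gamma\ge1$ with $\overline G\times\overline D\subset B_\gamma$. Since $Q\ne0$ on $\overline G\times\partial D$, estimate \eqref{eq:cone} provides $K\ge\gamma$ with the following property. For large $j$, for $Ks_j\le|\lambda|\le S_j/K$ and for $w\in\overline G$, the function $t\mapsto f(x_j+\lambda(w,t))$ has zeros in $D$ and none on $\partial D$. Set
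$$
U_j(\lambda,w)=\max\{u_j(x_j+\lambda(w,t)):\ t\in D,\ f(x_j+\lambda(w,t))=0\}.
$$
Locally, $U_j$ is the composition of a function as in Lemma \ref{lem:fiber} with the map $(\lambda,w)\mapsto\lambda w$. Hence it is psh in $(\lambda,w)$. Moreover
\begin{equation}\label{eq:Ubound}
0\le U_j(\lambda,w)\le M_j(\gamma|\lambda|).
\end{equation}

We claim that, after increasing $K$, there is a constant $H$ such that for large $j$
\begin{equation}\label{eq:real}
|\Im(\lambda t)|\le H
\end{equation}
for all the zeros $t$ above, whenever $\lambda$ is real and $w\in G_{1/4}$ is real. In the local case we claim this with $H=0$.

Otherwise, for every large integer $k$ there are $j_k\ge k$ and a real $\lambda_k$ with
$$
ks_{j_k}\le|\lambda_k|\le S_{j_k}/k
$$
for which \eqref{eq:real} fails, with $H=0$ in the local case and $H=k$ in the global case. We may assume that all the $\lambda_k$ have the same sign. The sequence $(x_{j_k},|\lambda_k|)$ is admissible, and by \eqref{eq:cone} its blow-up is again $Q$. This contradicts Lemma \ref{lem:sheets}, applied to the box $G\times D$ if $\lambda_k>0$ and to the box $(-G)\times(-D)$ if $\lambda_k<0$.

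By \eqref{eq:real} and the hypothesis on $u_j$,
\begin{equation}\label{eq:onreal}
U_j(\lambda,w)\le H\rho_j\le Hr_j\qquad\text{for real }\lambda\text{ and real }w\in G_{1/4}.
\end{equation}

{\bf Step 4: vanishing of the limit on a family of complex lines.}
Fix $\mu\in\C^*$ and $0<\epsilon<\min\{|\mu|,1/\gamma\}$. By \eqref{eq:scale}, for large $j$ the function $U_j(\cdot,w)$ is subharmonic near the annulus
$$
\epsilon r_j\le|\lambda|\le S_j/K,
$$
and this annulus contains $\mu r_j$. By \eqref{eq:Ubound}, the function is at most $M_j(r_j)$ on the inner circle and at most $M_j(S_j)$ on the outer circle. For real $w\in G_{1/4}$, Lemma \ref{lem:harmonic} i) and \eqref{eq:onreal} give
$$
\frac{U_j(\mu r_j,w)}{M_j(r_j)}\le\frac H{\phi_j(r_j)}+\frac{2\epsilon}{|\mu|}+2K|\mu|\,\frac{\phi_j(S_j)}{\phi_j(r_j)}.
$$
Let $j\to\infty$ and then $\epsilon\to0$. By \eqref{eq:range} and \eqref{eq:scale}, the left-hand side tends to zero, uniformly for real $w\in G_{1/4}$. For complex $w\in G$ it is bounded by a constant $C_\mu$, by \eqref{eq:normal}. Lemma \ref{lem:harmonic} ii) therefore yields
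$$
\frac{U_j(\mu r_j,w)}{M_j(r_j)}\le o(1)+C_\mu|\Im w|\qquad\text{on }G_{1/8}.
$$
The left-hand side is the maximum of $v_j$ over the fiber above $\mu w$ in the box $\mu G\times\mu D$. The bound holds on an open set and is continuous in $w$, so it is inherited by the regularized upper limit:
$$
v\big(\mu(w,g(w))\big)\le C_\mu|\Im w|\qquad\text{on }G_{1/8}.
$$
Consequently
\begin{equation}\label{eq:lines}
v=0\quad\text{on }\C^*E_i,\qquad E_i=\{(w,g(w)):\ w\in G_{1/8}\cap\R^{n-1}\}.
\end{equation}
The set $E_i$ is not pluripolar in $W_i$. By Lemma \ref{lem:lines}, $v\le1$ on $W_i$. Since $i$ was arbitrary, $v\le1$ on all of $W$.\\

{\bf Step 5: the contradiction.}
Choose $\kappa$ such that $|z_n|\le\kappa|z'|$ on $V(Q)$. For $t\ge2$ and large $j$, define on $\{|z'|<t\}$ the psh function
$$
\hat v_j(z')=\max\{v_j(z',z_n):\ |z_n|<\kappa t+1,\ f_j(z',z_n)=0\}.
$$
Two values of $t$ give the same function on their common domain when $j$ is large. By \eqref{eq:normal}, the $\hat v_j$ are locally uniformly bounded. So $\hat v=(\limsup_j\hat v_j)^*$ is psh on $\C^{n-1}$. Upper limits and regularization commute with finite maxima, and hence
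$$
\hat v(z')=\max\{v(z',z_n):\ (z',z_n)\in W\}\qquad\text{if }\Delta(z')\ne0.
$$
By Step 4, $\hat v\le1$ outside a proper algebraic set, and thus everywhere. It follows that $\hat v$ is a constant $c\ge0$.

Now $v\le c$ on $W$, and $v$ attains the value $c$ at a point of some $W_i$. By the maximum principle $v\equiv c$ on $W_i$, and \eqref{eq:lines} gives $c=0$. Hartogs' lemma then shows that $\hat v_j\to0$ uniformly on $\{|z'|\le1\}$. This contradicts the first identity in \eqref{eq:normal}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Test functions}
A blow-up without dense real zeros produces psh functions that are too large on $V$. We use the gluing with $|\Im z|$ that is customary in this subject; see \cite{MeiTayVog98,BraMeiTay04}.

\begin{Lemma}\label{lem:test}
Let $Q$ be a blow-up of $f$ along an admissible sequence $(x_j,r_j)$. Suppose that $Q$ does not have dense real zeros, and let $A>0$. Then there are constants $C,\rho\ge1$ and, for large $j$, continuous psh functions $u_j$ on $\C^n$ and points $z_j\in V\cap B_{Cr_j}(x_j)$ such that
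\begin{gather}
u_j\le|\Im z|+Cr_j\quad\text{on }\C^n,\qquad u_j\le\rho|\Im z|\quad\text{on }V,\label{eq:test1}\\
u_j(z_j)\ge A|\Im z_j|+r_j.\label{eq:test2}
\end{gather}
\end{Lemma}

\begin{proof}
Choose a polynomial $F$ that vanishes on $V(Q)\cap\R^n$ and a point $\zeta\in V(Q)$ with $F(\zeta)\ne0$. Fix $t>|\zeta|$ so large that
$$
t/4-|\zeta|^2/(2t)\ge A|\Im\zeta|+2.
$$
Choose $\epsilon>0$ so small that the continuous psh function
$$
\psi=\max\Big\{0,\ 1+\epsilon\log\big(|F|/\textstyle\max_{\overline{B_t}}|F|\big)\Big\}
$$
satisfies $\psi(\zeta)\ge1/2$. We have $\psi\le1$ on $\overline{B_t}$, and $\psi=0$ in a neighborhood of $V(F)$. The function
$$
w(z)=\frac t2\,\psi(z)+\frac{|\Im z|^2-|\Re z|^2}{2t}
$$
is psh, since its second term is pluriharmonic. On $\partial B_t$ we have $w\le|\Im z|^2/t\le|\Im z|$. Define $U=\max\{w,|\Im z|\}$ on $B_t$, and $U=|\Im z|$ elsewhere. Then $U$ is continuous and psh on $\C^n$, and
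$$
U\le|\Im z|+t/2,\qquad U(\zeta)\ge A|\Im\zeta|+2.
$$

Wherever $\psi=0$ we have $U=|\Im z|$. The compact set $V(Q)\cap\overline{B_t}\cap\operatorname{supp}\psi$ does not meet $\R^n$. Put $V_j=(V-x_j)/r_j$. By Hurwitz's theorem there is $c>0$ such that $|\Im z|\ge c$ on $V_j\cap\overline{B_t}\cap\operatorname{supp}\psi$ for large $j$. Hence $U\le\rho|\Im z|$ on $V_j$, with $\rho=1+t/(2c)$. Finally, choose $\zeta_j\in V_j$ with $\zeta_j\to\zeta$, and set
$$
u_j(z)=r_jU\big((z-x_j)/r_j\big),\qquad z_j=x_j+r_j\zeta_j.\qedhere
$$
\end{proof}

\subsection{Proofs of Theorems \ref{thm:local} and \ref{thm:analytic}}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Assume that every $Q\in\cB_\xi(f)$ has dense real zeros, and that $\PL_\loc(\xi)$ fails. Then for each large $j$ there are a psh function $u_j\le1$ on $V\cap B_{4R}(\xi)$, nonpositive at the real points, and a point $z_j\in V\cap B_{1/j}(\xi)$ with
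$$
u_j(z_j)>j|\Im z_j|.
$$
In particular $z_j$ is not real. Replace $u_j$ by $\max\{u_j,0\}$, and take $x_j=\Re z_j$, $\rho_j=2|\Im z_j|$ and $R_j=R$. Then $\phi_j(R)\le1/R$ and $\phi_j(\rho_j)\ge j/2$. This contradicts Proposition \ref{prop:decay}.

Conversely, let $\PL_\loc(\xi)$ hold with constants $A,r_1,r_2$, and suppose that some $Q\in\cB_\xi(f)$ does not have dense real zeros. Put $\Lambda=1+r_1$, and apply Lemma \ref{lem:test} with $\Lambda A$ in place of $A$. The scales of this blow-up tend to zero. So, by \eqref{eq:test1}, for large $j$ the function $u_j/\Lambda$ is at most $1$ on $B_{r_1}(\xi)$ and is nonpositive at the real points of $V$. Since $z_j\to\xi$, inequality \eqref{eq:test2} contradicts \eqref{eq:PLloc}.
\end{proof}

Theorem \ref{thm:analytic} follows by applying Theorem \ref{thm:local} to $f=P_m$ and using (H).

\subsection{Proof of Theorem \ref{thm:inverse}}

\begin{proof}[Proof of Theorem \ref{thm:inverse}]
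By (MTV), we have to show that the criterion is equivalent to $\PL(\log)$ for $V=V(P)$.

Assume that every $Q\in\cB_\infty(P)$ has dense real zeros, and that $\PL(\log)$ fails. For $A=j$ there is then $\varrho_j\ge1$ for which no constant $B$ works. Taking $B=2j^2\varrho_j$, we obtain a psh function $u_j$ on $V$ and a point $z_j\in V$ with
$$
u_j\le|\Im z|+O(\log(2+|z|)),\qquad u_j\le\varrho_j|\Im z|,\qquad u_j(z_j)>j|\Im z_j|+j^2\varrho_j.
$$
Replace $u_j$ by $\max\{u_j,0\}$, and take $x_j=\Re z_j$ and $\rho_j=|\Im z_j|+j\varrho_j$. Then $\rho_j\to\infty$, $u_j\le\rho_j|\Im z|$ and $\phi_j(\rho_j)\ge j$. The first bound on $u_j$ allows us to choose $R_j\ge\rho_j$ with $\phi_j(R_j)\le2$. This contradicts Proposition \ref{prop:decay}.

Conversely, let $\PL(\log)$ hold with constant $A$, and suppose that some $Q\in\cB_\infty(P)$ does not have dense real zeros. We first bound the centers. Fix a Euclidean norm on the polynomials of degree at most $m$, and for $s\ge1$ put
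$$
\chi(s)=\inf\big\{|x|:\ \|cP(x+r\,\cdot)-Q\|<1/s\text{ for some }r>s\text{ and }c>0\big\}.
$$
This function is finite, and it is semialgebraic by the Tarski--Seidenberg theorem. Hence it grows at most polynomially \cite[Section 2.6]{BocCosRoy98}. So $Q$ is a blow-up along a sequence with $r_j>j$ and $|x_j|\le Cj^L$ for some $L$.

Apply Lemma \ref{lem:test} to this sequence. By \eqref{eq:test1}, the functions $u_j$ satisfy the hypotheses of $\PL(\log)$ with one value of $\rho$, and hence \eqref{eq:PLlog} holds for all of them with one value of $B$. Together with \eqref{eq:test2}, this gives
$$
r_j\le B\log(2+|z_j|)\le B\log(2+Cr_j^L+Cr_j).
$$
This is false for large $j$.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:decidable}]
All the blow-ups involved have degree at most $m$. The relation $Q\in\cB_\infty(P)$ says that $Q\ne0$ and that for every $\epsilon>0$ there are $x\in\R^n$, $r>1/\epsilon$ and $c>0$ with $\|cP(x+r\,\cdot)-Q\|<\epsilon$. This is a first order formula over $\R$ in the real and imaginary parts of the coefficients. The same is true of the relation $Q\in\cB_\xi(P_m)$. By Lemma \ref{lem:dense}, having dense real zeros is also a first order property, since the factors of $Q$ have degree at most $m$. Tarski's effective quantifier elimination, applied to the criteria of Theorems \ref{thm:analytic} and \ref{thm:inverse}, gives the result.
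\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:harmonic}]
Every blow-up of a real harmonic polynomial is real and harmonic. It has dense real zeros by Lemma \ref{lem:murdoch}, applied to real and imaginary parts. Points i) and ii) now follow from Theorems \ref{thm:analytic} and \ref{thm:inverse}.

For iii), let $\sum a_{kl}\partial_k\partial_l$ be the principal part of $L$. After rescaling, the lower order terms carry a factor $r_j$ or $r_j^2$. So each $Q\in\cB_\xi(f)$ is a real polynomial with $\sum a_{kl}(\xi)\partial_k\partial_lQ=0$. A real linear change of variables makes $Q$ harmonic and preserves the density of real zeros. We conclude by Theorem \ref{thm:local}.
\end{proof}

\appendix
\section{Facts about plurisubharmonic functions}\label{app:psh}
We use the following standard results without proof; see \cite{Hor94,Kli91}. For a sequence of psh functions $w_j$ that is locally uniformly bounded, $(\limsup w_j)^*$ is psh. If this function is nonpositive, then $\limsup_j\sup_Kw_j\le0$ for every compact set $K$ (Hartogs' lemma). A psh function on $\C^k$ that is bounded above is constant. A nonempty open subset of $\R^k$ is not pluripolar in $\C^k$. The three lemmas below are also classical, and we prove them in the form used above.

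\begin{Lemma}\label{lem:fiber}
Let $G\subset\C^{n-1}$ be a ball and $D$ a disc. Let $F$ be holomorphic near $G\times\overline D$, with no zeros on $G\times\partial D$ and with some zero in $G\times D$. If $u\ge0$ is psh on $V(F)\cap(G\times D)$, then
$$
\hat u(z')=\max\{u(z',t):\ t\in D,\ F(z',t)=0\}
$$
is psh on $G$.
\end{Lemma}

\begin{proof}
The projection of the variety to $G$ is a finite branched cover. Outside a proper analytic set $\Sigma\subset G$, the variety is locally a disjoint union of graphs, so $\hat u$ is psh on $G\setminus\Sigma$. It is locally bounded on $G$, and therefore it extends across $\Sigma$ as a psh function by taking upper limits. At every point of the variety, $u$ equals its upper limit along the points that do not lie over $\Sigma$. Since the fibers depend continuously on $z'$, the extension coincides with $\hat u$.
\end{proof}

\begin{Lemma}\label{lem:harmonic}
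Let $\eta,M,M'\ge0$.
\begin{itemize}
\item[i)] Let $w$ be subharmonic near $\{a\le|\lambda|\le b\}$, where $0<a<b$. Suppose that $w\le\eta$ at the real points of this annulus, $w\le M$ on $\{|\lambda|=a\}$, and $w\le M'$ on $\{|\lambda|=b\}$. Then, on the annulus,
$$
w(\lambda)\le\eta+2Ma/|\lambda|+2M'|\lambda|/b.
$$
\item[ii)] Let $G\subset\C^k$ be a ball with real center and radius $\varrho$. If $w\le M$ is psh on $G$ and $w\le\eta$ on $G\cap\R^k$, then $w(z)\le\eta+8M|\Im z|/\varrho$ on $G_{3/4}$.
\end{itemize}
\end{Lemma}

\begin{proof}
The function $\omega(\lambda)=\frac2\pi\arg\frac{1+\lambda}{1-\lambda}$ is harmonic in the upper half of the unit disc. It equals $0$ on the diameter and $1$ on the arc, and $0\le\omega\le2|\lambda|$. For i), compare $w$ in the upper half of the annulus with $\eta+M\omega(a/\bar\lambda)+M'\omega(\lambda/b)$. The lower half is symmetric.

For ii), we may assume that $0<|\Im z|<\varrho/8$. Put $e=\Im z/|\Im z|$, and compare $w(\Re z+\lambda e)$ with $\eta+M\omega(4\lambda/\varrho)$ in the upper half of the disc $\{|\lambda|<\varrho/4\}$.
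\end{proof}

The last lemma is a form of the Sibony--Wong principle \cite{SibWon80}. We derive it from Kiselman's minimum principle \cite{Kis78}: if $\Phi(z,\tau)$ is psh on $W\times\C$, where $W$ is a connected complex manifold, and $\Phi$ does not depend on $\Im\tau$, then $\inf_\tau\Phi(\cdot,\tau)$ is psh on $W$ or identically $-\infty$.

\begin{Lemma}\label{lem:lines}
Let $W\subset\C^n\setminus\{0\}$ be a connected, locally closed complex submanifold that is invariant under multiplication by $\C^*$. Let $v\ge0$ be psh on $W$, with $v\le1$ on $W\cap B_1$. If $v=0$ on $\C^*E$ for some set $E$ that is not pluripolar in $W$, then $v\le1$ on $W$.
\end{Lemma}

\begin{proof}
The function $\Phi(z,\tau)=\max_{\theta\in\R}v(e^{\tau+i\theta}z)$ is psh on $W\times\C$ and does not depend on $\Im\tau$. For $\epsilon>0$, the function
$$
z\mapsto\inf_\tau\big(\Phi(z,\tau)-\epsilon\Re\tau\big)
$$
equals $-\infty$ on $E$. By the minimum principle, it is identically $-\infty$.

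Fix $z\in W$. For real $\tau$, the function $\Phi(z,\tau)$ is convex and nonnegative. By what we have just shown, $\liminf_{\tau\to+\infty}\Phi(z,\tau)/\tau\le\epsilon$ for every $\epsilon>0$. So $\Phi(z,\cdot)$ is nonincreasing. It is at most $1$ when $e^\tau|z|<1$, and hence $v(z)\le\Phi(z,0)\le1$.
\end{proof}

\end{document}
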